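\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\oZ}{\overline{Z}}
\newcommand{\oW}{\overline{W}}
\newcommand{\tZ}{\tilde{Z}}

\begin{document}

\title[Bulk Disorder and Polymer Pinning]{Bulk Disorder Creates a Depinning Transition in $2+1$ Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a Brownian directed polymer in $d+1$ dimensions, in a Gaussian environment of strength $\beta$ which is white in time and of finite range in space. The polymer also receives a reward $u$ per unit of time spent near a fixed line. For $d=2$, both the polymer without disorder and the annealed polymer are pinned to the line by every $u>0$. We prove that for every $\beta>0$ the quenched critical point is strictly positive, confirming the prediction of a disorder-induced depinning transition. For small $u$ the total contact time has an exponential moment which is bounded uniformly in the length of the polymer. As $\beta\to0$, the critical point is of exact order $\beta^2$. For $d\geq3$ it is bounded below uniformly in $\beta$.
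\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

We study a directed polymer which feels two potentials at once: a random one spread through the whole medium, and an attractive one concentrated along a line. The standard example is a flux line in a superconductor containing both point impurities and a columnar defect, for which the transverse dimension is $d=2$.

The free trajectories are those of a Brownian motion $X$ in $\RR^d$, with expectation $E^X$, started at $0$ unless we say otherwise. The \emph{disorder} is a white noise $\xi$ on $\RR\times\RR^d$, with law $\PP$ and expectation $\EE$. Fix a smooth even probability density $\varphi$ supported in the unit ball $B$, and let $R=\varphi*\varphi$. The bulk energy and the \emph{contact time} of a trajectory are
\[
 H_{s,t}(X)=\beta\int_s^t\!\!\int\varphi(X_r-x)\,\xi(dr,dx),\qquad L_T=\int_0^T\one_B(X_r)\,dr .
\]
A trajectory of length $T$ has Gibbs weight $\exp(H_{0,T}+uL_T)$, and $\langle\cdot\rangle^{\beta,u}_T$ denotes expectation for the resulting Gibbs measure. The quenched and annealed free energies are
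\begin{align*}
 f^q(\beta,u)&=\limsup_{T\to\infty}\frac1T\,\EE\log E^Xe^{H_{0,T}+uL_T},\\
 f^a(\beta,u)&=\lim_{T\to\infty}\frac1T\log\EE E^Xe^{H_{0,T}+uL_T}=\frac{\beta^2R(0)}2+F(u),
\end{align*}
where $F(u)$ is the top of the spectrum of $\frac12\nabla^2+u\one_B$. All our results hold equally with $\liminf$ in the first line. The polymer is \emph{pinned} when the defect raises the free energy, so the quenched critical point is
\[
 u_c^q(\beta)=\inf\{u:f^q(\beta,u)>f^q(\beta,0)\},
\]
and $u_c^a$ is defined in the same way from $f^a$. For $d\le2$ we have $F(u)>0$ for all $u>0$, so $u_c^a=0$. The questions are whether the disorder moves the critical point away from $0$ and, if so, by how much.

When the disorder lies only on the line, the corresponding questions have been answered. Alexander \cite{Al08} showed that weak disorder leaves the critical point unchanged if the excursion exponent is below $3/2$, and bounded the shift when it is between $3/2$ and $2$. Lower bounds on the shift, and finally an exact criterion, came in \cite{DGLT09}, \cite{AZ09} and \cite{BL18}. Simple random walk in $2+1$ dimensions has excursion exponent $1$ and was excluded in \cite{Al08}. For it, disorder on the line never separates the quenched and annealed critical points \cite{AZ10}.

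Much less is known when the disorder fills the bulk. There is no renewal structure, and the polymer which the defect must attract is itself a strongly disordered one. Following Tang and Lyuksyutov \cite{TL93}, Balents and Kardar \cite{BK93}, and Hwa and Nattermann \cite{HN95} (see also \cite{KL95}), physicists expect the following:
\begin{itemize}
\item[(i)] for $d=1$, every attractive defect pins the polymer;
\item[(ii)] for $d\ge2$ and $\beta>0$, a sufficiently weak defect does not.
\end{itemize}
For $d=2$, (ii) says that the disorder creates a phase transition where there was none. The rigorous work has concerned (i). Basu, Sidoravicius and Sly \cite{BSS14} proved it for two exactly solvable last passage models, and Alexander and Y{\i}ld{\i}r{\i}m \cite{AY15} bounded the critical point from above for lattice polymers at high temperature. To our knowledge (ii) has not been proved for $d=2$ in any model, at any temperature. Our main result establishes it at all temperatures.

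\begin{theorem}\label{T:main}
Let $d=2$. For every $\beta_1<\infty$ there exists $K_1=K_1(\varphi,\beta_1)>0$ such that for all $0<\beta\le\beta_1$,
\begin{equation}\label{E:main}
 \sup_{T>0}\ \EE\left\langle e^{K_1\beta^2L_T}\right\rangle^{\beta,0}_T\le2 .
\end{equation}
Consequently $u_c^q(\beta)\ge K_1\beta^2$, and
\[
 0=u_c^a<u_c^q(\beta)<\infty\quad\text{for every }\beta>0 .
\]
\end{theorem}

The bound \eqref{E:main} says more than that the free energy is unchanged. Since $\langle e^{uL_T}\rangle_T^{\beta,0}\ge1$ for $u\ge0$, it shows that for $0\le u<K_1\beta^2$ the contact time has a bounded exponential moment under $\EE\langle\cdot\rangle_T^{\beta,u}$. Without disorder, $L_T$ diverges even at $u=0$.

The next theorem shows that $\beta^2$ is the correct order. It is the analog, for bulk disorder, of the matching bounds on the shift in \cite{Al08} and \cite{AZ09}.

\begin{theorem}\label{T:order}
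Let $d=2$. Then
\[
 0<\liminf_{\beta\to0}\frac{u_c^q(\beta)}{\beta^2}\le\limsup_{\beta\to0}\frac{u_c^q(\beta)}{\beta^2}\le\frac1{2\pi}.
\]
\end{theorem}

For $d\ge3$ there is already a positive threshold without disorder. Strong disorder could conceivably destroy it, since it concentrates the polymer on a few favorable corridors. This does not happen, and the proof of (ii) is thereby completed.

\begin{theorem}\label{T:highd}
Let $d\ge3$. There exists $u_0>0$, depending only on $d$, such that $\EE\langle e^{u_0L_T}\rangle_T^{\beta,0}\le2$ for all $\beta$ and $T$. In particular $u_c^q(\beta)\ge u_0$ for all $\beta$.
\end{theorem}

The proof of Theorem \ref{T:main} has three parts. First, the law of the disorder is invariant under shears. This bounds the probability of any pattern of returns to the line by essentially its Brownian value, times a power of the probability that the polymer moves only diffusively between the return times. The Brownian bound suffices for $d\ge3$ and fails by a logarithm for $d=2$. Second, we show that diffusive lingering during $k$ given intervals costs a power of the length of \emph{each} interval. Superdiffusivity of the typical polymer would not be enough here, because the defect can select atypical stretches. The idea is to raise the disorder slightly along a lingering path, so that it beats all its sheared competitors. In $d=2$, raising the disorder uniformly in a tube is just too expensive. The third part therefore finds a random set, of polynomially small density and adapted in reversed time, in which the polymer spends a positive fraction of its time. We raise the disorder only there.

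Several ingredients have antecedents. Shifting the disorder in a tube to force wandering goes back to Newman and Piza \cite{NP95}; see \cite{La11} for Brownian polymers and \cite{DEP24} for a recent form. Lemma \ref{L:isolate} is in the spirit of the isolation lemma of \cite{MVV87}. Ehrhard's inequality is used for convex functionals in \cite{PV18}, and for partition functions in \cite{LX26}. Restarting the polymer when its partition function has become large is a device of Junk \cite{Ju22}. Defining a fluctuation scale through tails, and showing that it is attained at well chosen lengths, follows \cite{BSS23}.

\section{Preliminaries on Shears and Fluctuation Scales}\label{S:prelims}

We take $d=2$ and $0<\beta\le\beta_1$ unless stated otherwise. The positive constants $c,C$, which may change from line to line, and the constants $K_i$ depend only on $\varphi$ and $\beta_1$. ``Large'' means larger than such a constant.

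Let $f=f^q(\beta,0)$ and $\gamma=f^a(\beta,0)-f$; both lie in $[0,C]$. With $p_t$ the heat kernel, set
\[
 W_{s,t}(x,y)=E^X\big[e^{H_{s,t}-f(t-s)}\mid X_s=x,X_t=y\big],
\]
\[
 Z_{s,t}(x,y)=p_{t-s}(y-x)W_{s,t}(x,y),\qquad Z_{s,t}(x)=\int Z_{s,t}(x,y)\,dy .
\]
We abbreviate $Z_t=Z_{0,t}(0)$ and $W_t=W_{0,t}(0,0)$. We write $Z[G]$ when a function or event $G$ is inserted in the path integral. Let $\mu_T$ be the Gibbs measure at $u=0$. Let $\bP_T=\PP(d\xi)\mu_T(dX)$, with expectation $\bE_T$.

For any nonrandom continuous path $b$, the fields $X\mapsto H(X+b)$ and $X\mapsto H(X)$ have the same law. We call this \emph{shear invariance}. In particular $W_{s,t}(x,y)$ is stationary in $(x,y)\in\RR^4$. By Jensen's inequality, the functions
\[
 a(t)=-\EE\log Z_t,\qquad A(t)=-\EE\log W_t
\]
are therefore subadditive, with $0\le a(t)\le A(t)\le Ct$ and $a(t)=o(t)$.

If $Y$ is the logarithm of a partition function of length $t$, Gaussian concentration gives
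\begin{equation}\label{E:conc}
 \EE e^{\theta(Y-\EE Y)}\le e^{C\theta^2t},\qquad\theta\in\RR .
\end{equation}
Such a $Y$, or a supremum of such, is also a convex functional of $\xi$. Ehrhard's inequality \cite{Eh83} says that for a convex function $Y$ of a Gaussian vector, the standard normal quantile of $\PP(Y\le y)$ is concave in $y$. Equivalently, with $\mN$ standard normal,
\begin{equation}\label{E:ehr}
 Y\text{ has the law of }q(\mN),\quad q\text{ convex and nondecreasing.}
\end{equation}
This extends to integrable convex functionals of $\xi$ by conditioning on finitely many coordinates. Note that $q(0)\le\EE Y$.

\begin{lemma}\label{L:displ}
Let $\sigma=1+\|\log Z_t-\EE\log Z_t\|_4$. Then $\bE_t\max_{r\le t}|X_r|^4\le C(t\sigma)^2$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the increment of $X$ over a subinterval of length $s$. By shear invariance, $\mu_t(e^{v\cdot\Delta})=e^{s|v|^2/2}Z'/Z_t$, where $Z'$ has the law of $Z_t$. Hence $\|(v\cdot\Delta)_+\|_4\le s|v|^2/2+C\sigma$. Taking $s|v|^2=\sigma$ gives $\bE_t|\Delta|^4\le C(s\sigma)^2$, and Kolmogorov's criterion applies.
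\end{proof}

Consider times $0=t_0<t_1<\dots<t_k\le T$ with $\ell_i=t_i-t_{i-1}\ge1$. Write $I_i=[t_{i-1},t_i]$ and $\Delta_i=X_{t_i}-X_{t_{i-1}}$. We identify $b=(b_1,\dots,b_k)$ with the path from $0$ which is linear on $I_i$ with increment $b_i$, and constant after $t_k$. Let $\mu^b$ be $\mu_T$ tilted by $\exp(\sum_ib_i\cdot\Delta_i/\ell_i)$. By shear invariance,
\begin{equation}\label{E:shear}
 \EE\mu^b(X-b\in\cdot)=\bP_T(X\in\cdot).
\end{equation}

\begin{lemma}\label{L:density}
The density $\varrho$ of $(X_{t_1},\dots,X_{t_k})$ under $\mu^b$ satisfies $\EE\varrho(x)^2\le C^k$ for all $x$. The same holds for the polymer with fixed endpoint, if $t_k\le T-1$.
\end{lemma}

\begin{proof}
Let $H'$ be the energy collected within time $1/2$ of $t_1,\dots,t_k$. Let $\mu'$ and $\varrho'$ correspond to the polymer with $H'$ removed. Under $\mu'$, given the path outside these windows, the $X_{t_i}$ are independent Gaussians with variance at least $1/4$, so $\varrho'\le1$. Since $\varrho(x)=\varrho'(x)\mu'(e^{H'}\mid x)/\mu'(e^{H'})$, the Jensen and Schwarz inequalities give
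\[
 \EE\varrho(x)^2\le\big(\EE\mu'(e^{4H'}\mid x)\ \EE\mu'(e^{-4H'})\big)^{1/2}\le C^k .\qedhere
\]
\end{proof}

For lattice polymers, $\gamma>0$ was proved in \cite{La10}, and its size was found in \cite{BL17}; see also \cite{BN26}. We need a bound for our model, and use the coarse-graining scheme of \cite{La10}.

\begin{lemma}\label{L:gamma}
We have $\gamma\ge e^{-C/\beta^2}$.
\end{lemma}

\begin{proof}
Let $\tZ_{s,t}=e^{-\gamma(t-s)}Z_{s,t}$, so that $\EE\tZ_{s,t}(x)=1$, and let $U=\int\varphi(x)\tZ_{0,m}(x)dx$. Let $M(\theta,y)$ be the mean of $\exp(\theta\int_0^mR(X_r-X_r')dr)$ for independent Brownian motions with $X_0-X_0'=y$. Then $\EE U^2=M(\beta^2)$, where $M(\theta)=\int R(y)M(\theta,y)dy$.

Let $K$ be large, and choose $m$ so that $\EE U^2=M:=K/\beta^2$. When $m\ge jm'$, the $j$th term of the exponential series is at least $(c\beta^2\log m')^j$. Hence $1\le m\le e^{C/\beta^2}\log M$.

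We first show that $U$ can be truncated. The kernel $p_1$ is bounded by a summable combination of translates of $\varphi$. Bounding $R$ by $R(0)$ in the first unit of time and using the triangle inequality in $L^2$, we get $M(\theta,y)\le M(\theta,0)\le CM(\theta)$ for $\theta\le2\beta_1^2$. The Markov property then gives $M'(\theta)\le CM(\theta)^2/\theta$. Thus $M((1+\delta)\beta^2)\le2M$ for $\delta=c/M$, and Nelson's hypercontractive inequality gives $\|U\|_{2+\delta}^2\le2M$. So $\EE[U^2;U>\lambda]\le M/4$ for $\lambda=e^{CM}$. Let $U'$ be the contribution to $U$ of paths staying within distance $\lambda m$ of $0$, and let $\psi=\min(U',\lambda)$. Since $\EE(U-U')^2\le e^{Cm-c\lambda^2m}$, we have
\[
 \EE\psi^2\le M,\qquad\EE[\psi U]\ge M/2 .
\]

Let $\psi(r,x)$ be the space-time translate of $\psi$, let $n=(\lambda m)^{10}$, and define the backward It\^o integral
\[
 Y=\int_0^{n-m}\!\!\int_{|x|\le K'\sqrt n}\psi(r,x)\,\xi(dr,dx).
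\]
Its variance is at most $\pi K'^2n^2M$. For $|x|\le\sqrt n$, let $\tilde P_x$ be the law under which $X$ is a Brownian motion from $x$ and $\xi-\beta\varphi(X_r-\cdot)$ is an independent white noise.

Under $\tilde P_x$, $Y$ is the sum of a martingale part and a drift. Given $X$, the variable $\psi(r,y)$ keeps its $\PP$-law unless $X$ comes within $\lambda m+2$ of $y$ during $[r,r+m]$. So the martingale part has variance at most $\pi K'^2n^2M+Cn\lambda^4m^2$. If $\max|X|\le(K'-1)\sqrt n$, the drift is $\beta\int(\varphi*\psi)(r,X_r)dr$. This integrand is stationary, $m$-dependent and bounded by $\lambda$, and its mean is $\EE[\psi U]$. Given $\epsilon>0$, take $K'$ and then $K$ large. By Chebyshev's inequality, $E=\{Y\ge\beta nM/8\}$ satisfies $\PP(E)\le\epsilon$ and $\tilde P_x(E^c)\le\epsilon$.

Let $G=\epsilon\one_E+\one_{E^c}$, so $\EE G^{-1}\le2$. Decompose $\tZ_{0,jn}(0)$ according to the squares of side $\sqrt n$ containing $X_n,\dots,X_{jn}$. In each term, apply the Schwarz inequality with the product of the corresponding translates of $G$. For small $\epsilon$ this gives
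\[
 \EE\tZ_{0,jn}(0)^{1/2}\le\Big(\sum_{z\in\ZZ^2}\big[2\min(2\epsilon,Ce^{-c|z|^2})\big]^{1/2}\Big)^j\le e^{-j}.
\]
Hence $\gamma\ge2/n$.
\end{proof}

We next define a scale which dominates all fluctuations at length $t$. For $t-s\ge3$, let $\oZ_{s,t}$ and $\oW_{s,t}$ be the conditional expectations of $Z_{s,t}$ and $W_{s,t}$ given the disorder in $[s+1,t-1]$. For $v=(x,y)\in\RR^4$ put $w_t(v)=\log\oW_{0,t}(x,y)$. The first and last unit steps are now Gaussian, so $w_t$ and $\log\oZ$ become convex when $|v|^2/2$ is added. For any $g$ with $g+C|v|^2$ convex, Jensen's inequality on unit balls gives
\begin{equation}\label{E:submean}
 \sup g\le\log\int e^g+C .
\end{equation}
Define
\[
 \Gamma_t^r=\sup_v\Big(w_t(v)-\frac{|v|^2}r\Big),\qquad\Gamma_t=\Gamma_t^{4t},\qquad\mM(\theta,t)=\EE e^{\theta\Gamma_t},
\]
and observe that
\begin{equation}\label{E:ZGamma}
 \log\oZ_{0,t}(0)\le\Gamma_t+\log2 .
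\end{equation}
Part (iii) of the next lemma is a crude version of the rate of convergence in \cite{AZ13}.

\begin{lemma}\label{L:Gamma}
For $0<\theta\le1$, $t\ge3$ and $\epsilon>0$:
\begin{itemize}
\item[(i)] $\EE\exp\big(\theta\sup_v(w_t(v)-\epsilon|v|^2/t)\big)\le C(\epsilon)\mM(\theta,t)$;
\item[(ii)] $\mM(\theta,2t)\le Ct^{2\theta}\mM(\theta,t)^2$;
\item[(iii)] $A(t)\le C\sqrt t\log t$.
\end{itemize}
\end{lemma}

\begin{proof}
Tile $\RR^4$ by cubes of side $\sqrt{t/\theta}$. On each cube, $w_t$ is at most $1/\theta$ plus a copy of $\Gamma_t$. Summing over cubes gives (i).

By \eqref{E:submean}, $e^{\Gamma_{2t}}\le C\int\oW_{0,2t}(v)e^{-|v|^2/8t}dv$. Averaging over the disorder in $[t-1,t+1]$ can only increase the $\theta$th moment of this integral. It replaces $\oW_{0,2t}(x,y)$ by
\[
 \int p_{t/2}\Big(z-\frac{x+y}2\Big)\oW_{0,t}(x,z)\oW_{t,2t}(z,y)\,dz .
\]
The resulting triple integral is at most $Ct^2$ times the exponential of the sum of two independent suprema as in (i). This proves (ii).

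By \eqref{E:ZGamma}, $\log\mM(\theta,T)\ge-a(T)-1=-o(T)$. Iterating (ii) therefore gives $\log\mM(\theta,t)\ge-C\log t$. On the other hand, by semiconvexity the supremum defining $\Gamma_t$ may be restricted to $\ZZ^4$ at a bounded cost, so \eqref{E:conc} gives
\begin{equation}\label{E:Mcrude}
 \mM(\theta,t)\le C(t/\theta)^2e^{-\theta A(t)+C\theta^2t}.
\end{equation}
Take $\theta=t^{-1/2}$ to obtain (iii).
\end{proof}

The argument for \eqref{E:Mcrude} also shows that $\Gamma_t$ has all exponential moments. For $t\ge3$ let $\kappa(t)=\inf\{\kappa>0:\EE e^{(\Gamma_t)_+/\kappa}\le2\}$, and set
\[
 \alpha(t)=\max\Big(\log t,\ \sup_{3\le r\le t}\kappa(r),\ \sup_{r\le t}A(r)\Big),\qquad D(t)=\sup_{r\le t}\EE|\log Z_r| .
\]
By \eqref{E:Mcrude}, Lemma \ref{L:Gamma}(ii) and subadditivity,
\begin{equation}\label{E:doubling}
 \alpha(6)\le C,\qquad\alpha(2t)\le C\alpha(t).
\end{equation}
Let $Y$ be $\log Z_t$, $\log\oZ_{0,t}(0)$ or $\log W_t$, and let $\alpha\ge\alpha(t)$. Then $\EE e^{Y/\alpha}\le C$ and $\EE Y\ge-\alpha$, so $\EE|Y|\le C\alpha$. In \eqref{E:ehr} we have $q(-z)\ge2q(0)-q(z)$, and hence
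\begin{equation}\label{E:tails}
 \PP(|Y|\ge x\alpha)\le Ce^{-x},\qquad D(t)\le C\alpha(t).
\end{equation}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Let $\ell_0=\exp(K_2/\beta^2)$, with $K_2$ large enough for all that follows. Let $\eta>0$ be a small constant, specified below. With the notation preceding \eqref{E:shear}, set
\[
 S=\sum_{i=1}^k\log\ell_i,\qquad\Theta=\bE_T\exp\Big(-\sum_{i=1}^k\frac{|\Delta_i|^2}{\ell_i}\Big).
\]
We say $X$ \emph{lingers} in $I_i$ if $|\Delta_i|\le\ell_i^{1/2+\eta}$ and, during $I_i$, $X$ spends time at least $\ell_i^{1-\eta}$ within distance $\ell_i^{1/2+\eta}$ of $X_{t_{i-1}}$. We will prove the following two properties.
\begin{itemize}
\item[(P1)] For every $d\ge2$, with constants $C$ and $c\le1$ depending only on $d$,
\[
 \bP_T(|\Delta_i|\le2\text{ for all }i)\le C^k\,\Theta^c\prod_i\ell_i^{-d/2}.
\]
\item[(P2)] If $J\subset\{1,\dots,k\}$ and $\sum_{i\in J}\log\ell_i\ge S/3$, then
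\[
 \bE_T\Big[\prod_{i\notin J}e^{-|\Delta_i|^2/\ell_i};\ X\text{ lingers in }I_i\text{ for all }i\in J\Big]\le\ell_0^{Ck}e^{-\eta S/3}.
\]
\end{itemize}

We first deduce the theorem. Writing $L[s,T]$ for the contact time in $[s,T]$, we have for $u\ge0$
\[
 e^{uL[s,T]}\le1+ue^u\int_s^T\one_B(X_t)e^{uL[t+1,T]}dt .
\]
Iterating from $s=1$ and using (P1) gives
\begin{equation}\label{E:expand}
 \bE_Te^{uL_T}\le e^u\sum_{k\ge0}(Cue^u)^k\int_{[1,\infty)^k}\Theta^c\prod_i\frac{d\ell_i}{\ell_i^{d/2}},
\end{equation}
where $\Theta$ is taken to be $0$ if $t_k>T$.

Call $i$ \emph{fast} if $|\Delta_i|>\ell_i^{1/2+\eta}$, and \emph{brief} if $i$ is not fast and $X$ does not linger in $I_i$. One of the three classes (fast, brief, lingering) carries at least a third of $S$. We bound the contribution of each case to the average of $\Theta$ over a box $\prod_i[2^{j_i},2^{j_i+1}]$. Write $|j|=\sum j_i$.

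In the fast case the integrand defining $\Theta$ is at most $C^ke^{-S/3}$. The lingering case is covered by (P2). For the brief case, fix $X$ and $t_{i-1}$. If $\ell'\le\ell$ both make $i$ brief, then $|X_{t_{i-1}+\ell'}-X_{t_{i-1}}|\le\ell^{1/2+\eta}$. So the values $\ell_i\le2^{j_i+1}$ which make $i$ brief have measure at most $2^{(j_i+1)(1-\eta)}$. Integrating over $\ell_k,\dots,\ell_1$ in turn, we see that the fraction of the box on which all $i\in J$ are brief is at most $\prod_{i\in J}2^{1-\eta j_i}$.

Summing over $J$, we conclude that the average of $\Theta$ over the box is at most $\min(1,\ell_0^{Ck}2^{-\eta|j|/3})$. By Jensen's inequality, the average of $\Theta^c$ is at most
\[
 \big(\ell_0^{Ck}2^{-\eta|j|/3}\big)^{c/\log\ell_0}\le C^ke^{-c|j|/\log\ell_0}.
\]
The integral in \eqref{E:expand} is therefore at most $(C\log\ell_0)^k=(CK_2/\beta^2)^k$, which proves \eqref{E:main}. Since
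\[
 0\le\EE\log\langle e^{uL_T}\rangle_T^{\beta,0}\le\log2\quad\text{for }0\le u\le K_1\beta^2,
\]
we get $u_c^q(\beta)\ge K_1\beta^2$. Restricting to paths which stay in $B$ and using Jensen's inequality gives $f^q(\beta,u)\ge u-C$, so $u_c^q(\beta)<\infty$.

\medskip
It remains to establish (P1) and (P2), and we start with (P1). Let $N=dk$ and $\zeta=(\Delta_i/\sqrt{\ell_i})_{i\le k}\in\RR^N$. For $v\in\RR^N$ let $Z^v=Z_T[e^{v\cdot\zeta-|v|^2/2}]$, with Gibbs measure $\mu^{(v)}$. The field $Z^v$ is stationary in $v$, and $\log Z^v+|v|^2/2$ is convex. Let $v_*$ minimize $Z^v$ over $Q=[-\frac12,\frac12]^N$, and put
\[
 M=Z_T\big[|\zeta|\le2\sqrt N\big],\qquad s=M/Z^{v_*}.
\]
If $v\in Q$ and $|\zeta_i-v_i|\le2/\sqrt{\ell_i}$ for all $i$, then $|\zeta|\le2\sqrt N$. Integrating \eqref{E:shear} over $v\in Q$ thus gives
\begin{equation}\label{E:smear}
 \bP_T(|\Delta_i|\le2\text{ for all }i)\le C^N\,\EE s\,\prod_i\ell_i^{-d/2}.
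\end{equation}
We must show that $\EE s\le C^N\Theta^c$. The difficulty is that $1/Z^v$ may have a very narrow peak near $v_*$.

Since $Z^v\ge M\exp(-2\sqrt N|v|-|v|^2/2)$, we have $s\le e^{2N}$, so $\lambda=3N-\log s\ge N$. The same bound shows that the strictly convex function
\[
 U(h)=\log Z^{v_*+h}-\log Z^{v_*}+|h|^2
\]
satisfies $U(h)\ge|h|^2/4-C\lambda$. Hence $\Omega=\{U\le N\}$ is a convex body with $0$ in its interior, lying in $\{|h|^2\le C\lambda\}$. For $v\in v_*+\Omega$ we have $Z^v\le e^NM/s$, so
\[
 Y_1:=\int e^{-|v|^2}\mu^{(v)}\big(e^{-|\zeta-v|^2}\big)\,dv\ge e^{-C\lambda}|\Omega| .
\]
Next let $\Psi(x)$ be the minimizer of $v\mapsto\log Z^v+|v-x|^2$, and let $\Omega^\circ$ be the polar body of $\Omega$. If $y\in N\Omega^\circ$, convexity gives $U(h)\ge y\cdot h$ for $h\notin\Omega$. So $U(h)-y\cdot h$ is minimized in $\Omega$, which means that $\Psi(v_*+y/2)\in v_*+\Omega$. Therefore
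\[
 Y_2:=\int e^{-|\Psi(x)|^2}dx\ge e^{-C\lambda}(N/2)^N|\Omega^\circ| .
\]
The Bourgain--Milman inequality \cite{BM87} states that $|\Omega||\Omega^\circ|\ge(c/N)^N$ for every convex body in $\RR^N$ with $0$ in its interior. Thus $Y_1Y_2\ge e^{-2C_1\lambda}$ for a constant $C_1\ge1$.

By \eqref{E:shear}, $\EE Y_1=\pi^{N/2}\Theta$. Since $\Psi(x)-x$ has the law of $\Psi(0)$, $\EE Y_2=\pi^{N/2}$. Hence
\[
 \EE s=e^{3N}\EE e^{-\lambda}\le e^{3N}\big(\EE\sqrt{Y_1Y_2}\big)^{1/C_1}\le C^N\Theta^{1/2C_1},
\]
and (P1) is proved.

\medskip
For (P2) we need the sparse set described in the introduction. It is constructed in Section \ref{S:sparse}.

\begin{proposition}\label{P:sparse}
There are constants $0<\delta<1/10$ and $c_0>0$ as follows. For every $T\ge\ell_0^{1/3}$ there is a random field $\chi:[0,T]\times\RR^2\to[0,1]$ such that
\begin{itemize}
\item[(a)] $\chi(r,\cdot)$ is a function of the disorder in $(r,T]$, and this function commutes with spatial translations;
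\item[(b)] $\EE\chi(r,x)\le T^{-3\delta}$;
\item[(c)] adding to $\xi$ a function bounded by $\vartheta$ changes $\chi$ by at most $\vartheta T$;
\item[(d)] with $\bP_T$-probability at least $1-\exp(-T^{0.9})$,
\[
 \int_0^T\chi(r,X_r+y)\,dr\ge c_0T\quad\text{for all }|y|\le1 .
\]
\end{itemize}
\end{proposition}

We now fix $\eta=\delta/40$. Consider one interval of length $\ell\ge\ell_0$, shifted to be $[0,\ell]$. Cut it into $m=\lfloor\ell^{2/3}\rfloor$ \emph{pieces} of length $t=\ell/m$, and define $\chi$ on each piece by Proposition \ref{P:sparse}. Then $\EE\chi\le\ell^{-\delta}$. Let
\[
 \mB=\{b\in\ell^{1/2+4\eta}\ZZ^2:|b|\le\ell^{1/2+6\eta}\},\qquad\text{so }|\mB|\ge\ell^{4\eta}.
\]
A \emph{tube} with \emph{slope} $b\in\mB$ is a set $z=\{(r,x):0\le r\le\ell,\ x-br/\ell\in Q\}$, where the \emph{base} $Q$ is a square of the grid of side $\ell^{1/2+\eta}$. Its \emph{score} is
\[
 \sigma_z(X)=\iint_z\chi(r,x)\varphi(X_r-x)\,dx\,dr .
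\]
The measure $\varphi(X_r-x)\,dx\,dr$ has total mass $\ell$, and two distinct tubes overlap during a time at most $C\ell^{1-3\eta}$. So for fixed $\epsilon$ and large $\ell$, the Bonferroni inequality gives, for every path,
\begin{equation}\label{E:fewtubes}
 \#\{z:\sigma_z(X)\ge\epsilon\ell^{1-\eta}\}\le2\ell^\eta/\epsilon .
\end{equation}

A piece is \emph{rich} if the inequality in (d) holds on it and $X$ oscillates by at most $\sqrt\ell$ on it. The interval is \emph{normal} if
\begin{itemize}
\item[(N1)] the pieces which are not rich have total length at most $\ell^{0.97}$;
\item[(N2)] $|X_r-X_0|\le\ell^2$ throughout;
\item[(N3)] every tube $z$ with base within distance $2\ell^2$ of $X_0$ satisfies
\[
 \iint_z\chi^2\le2\ell^{2+2\eta-\delta},\qquad\Big|\iint_z\chi\,d\xi\Big|\le\ell^{1+2\eta-\delta/2}.
\]
\end{itemize}
The last integral is a backward It\^o integral. Intervals shorter than $\ell_0$ are never normal. Let $\mu^{x,y}$ denote the polymer measure on $[0,\ell]$ from $x$ to $y$.

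\begin{lemma}\label{L:normal}
If $\ell\ge1$ and $|y-x|\le2\ell^{1/2+6\eta}$, then
\[
 \EE\mu^{x,y}(\text{not normal})\le(\ell_0/\ell)^{36}.
\]
\end{lemma}

\begin{proof}
We may assume $\ell\ge\ell_0$. Call an event negligible if its probability is at most $C\exp(-\ell^c)$.

The integral $\iint_z\chi$ is a sum of $m$ independent terms in $[0,t\ell^{1+2\eta}]$, and it has mean at most $\ell^{2+2\eta-\delta}$. Only polynomially many tubes occur in (N3). Hoeffding's inequality and the exponential martingale inequality thus show that failure of (N3) is negligible. By Lemma \ref{L:Gamma}(iii) and \eqref{E:conc}, off a negligible event,
\begin{equation}\label{E:Zlower}
 Z_{0,\ell}(x,y)\ge\exp(-\ell^{0.6}).
\end{equation}
Paths violating (N2) have expected weight at most $e^{C\ell-c\ell^3}$, so they are negligible too.

Call a point $x'$ \emph{regular} for a piece $[s,s+t]$ other than the last if
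\[
 Z_{s,s+t}(x')\le\exp(t^{0.6}),\qquad Z_{s,s+t}[\text{not rich}](x')\le\exp(-t^{0.8}).
\]
For the last piece we require instead $Z_{s,\ell}(x',y)\le\exp(t^{0.6})$. Paths oscillating by more than $\sqrt\ell$ on a piece have expected weight at most $e^{Ct-ct^2}$. With \eqref{E:conc} and Proposition \ref{P:sparse}(d), this shows that irregularity of a fixed point is negligible. By Lemma \ref{L:density} and the Schwarz inequality, it is then negligible that (N2) holds and $X$ begins some piece at an irregular point.

Finally, consider paths which begin every piece at a regular point and have at least $mt^{-0.1}$ non-rich pieces before the last. Integrating one piece at a time from the right, we find that their total weight is at most
\[
 2^m\exp(mt^{0.6}-mt^{0.7})\le\exp(-c\ell^{0.9}).
\]
By \eqref{E:Zlower} they are negligible. Since $\ell t^{-0.1}+t\le\ell^{0.97}$, this gives (N1).
\end{proof}

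The next lemma is the heart of (P2). We attach an index $i$ to the objects defined above for the interval $I_i$.

\begin{lemma}\label{L:isolate}
Let $J'$ be a set of indices with $\ell_i\ge\ell_0$, and fix $b_i$ for $i\notin J'$. Let $E_b$ be the event that for every $i\in J'$, $I_i$ is normal for $X$ and $X-b$ lingers in $I_i$. Then
\[
 \sum_{b_i\in\mB_i,\ i\in J'}\EE\mu^b(E_b)\le\prod_{i\in J'}C\ell_i^{2\eta}.
\]
\end{lemma}

\begin{proof}
Suppose $E_b$ occurs, and let $i\in J'$, $\ell=\ell_i$. By lingering and (N1), there are rich pieces of total length at least $\ell^{1-\eta}/2$ on which $X-b$ stays within $2\ell^{1/2+\eta}-1$ of its value at $t_{i-1}$. On these pieces, the unit ball around $X_r$ is covered by $25$ fixed tubes of slope $b_i$. One of them has score at least $2c_1\ell^{1-\eta}$, where $c_1=c_0/100$. By \eqref{E:fewtubes}, one of the levels
\[
 \tau_i=c_1\ell^{1-\eta}+5j\ell^{1-3\eta},\qquad1\le j\le2\ell^\eta/c_1+1,
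\]
is at distance at least $2\ell^{1-3\eta}$ from all scores. The set $\mZ_i=\{z:\sigma_z>\tau_i\}$ has at most $C\ell^\eta$ elements and contains a tube of slope $b_i$. Let $\nu_i$ be the rank of this tube in $\mZ_i$, for a fixed ordering of all tubes.

There are at most $C\ell_i^{2\eta}$ choices of $(\tau_i,\nu_i)$. Fix one for each $i\in J'$. Then $b_i$ is a function of $\mZ_i$. Let $E_\mZ$ be the part of $E_b$ corresponding to these choices and to a given value $\mZ=(\mZ_i)_{i\in J'}$. It suffices to show that
\begin{equation}\label{E:isogoal}
 \sum_\mZ\EE\mu^{b(\mZ)}(E_\mZ)\le e^{4|J'|}.
\end{equation}

Let $\mu^*$ be the polymer measure tilted only by the $b_i$ with $i\notin J'$. With $\vartheta_i=\ell_i^{-1+16\eta}$, define
\[
 \Phi_\mZ(X)=\sum_{i\in J'}\Big(\frac{b_i\cdot\Delta_i}{\ell_i}-\beta\vartheta_i\sum_{z\in\mZ_i}\big(\sigma_z(X)-\tau_i\big)\Big).
\]
Let $E_\mZ'$ be the event that for each $i\in J'$ we have $|\Delta_i|\le2\ell_i^{1/2+6\eta}$, $\mZ_i=\{z:\sigma_z>\tau_i\}$, and all scores in $I_i$ are at distance at least $\ell_i^{1-3\eta}$ from $\tau_i$. These events are disjoint. Put
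\[
 G_\mZ(\xi)=\frac{\mu^*(e^{\Phi_\mZ};E_\mZ')}{\mu^*(e^{\Phi_\mZ})}.
\]
For $X\in E'_{\mZ'}$, the $i$th term of $\Phi_\mZ-\Phi_{\mZ'}$ equals
\[
 \frac{(b_i-b_i')\cdot\Delta_i}{\ell_i}+\beta\vartheta_i\sum_{z\in\mZ_i\triangle\mZ_i'}|\sigma_z-\tau_i| .
\]
This vanishes if $\mZ_i=\mZ_i'$. Otherwise it is at least $-4\ell_i^{12\eta}+\beta\ell_i^{13\eta}$, which is positive because $\ell_i\ge\ell_0$. So the denominator of each $G_\mZ$ is at least the sum of all the numerators, and
\begin{equation}\label{E:sumG}
 \sum_\mZ G_\mZ\le1 .
\end{equation}

Now fix $\mZ$ and let $h=\chi\sum_{i\in J'}\vartheta_i\sum_{z\in\mZ_i}\one_z$. Replacing $\xi$ by $\xi+h$ adds exactly $\beta\sum_i\vartheta_i\sum_{z\in\mZ_i}\sigma_z(X)$ to the energy of every path. On $I_i$ we have $|h|\le C\ell_i^{-1+17\eta}$, so by Proposition \ref{P:sparse}(c) each score changes by at most $\ell_i^{1/2}$. Hence $\Phi_\mZ$ changes by at most $|J'|$, and a path in $E_\mZ$ for $\xi$ lies in $E_\mZ'$ for $\xi+h$. Therefore
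\[
 \mu^{b(\mZ)}(E_\mZ)\le e^{2|J'|}G_\mZ(\xi+h).
\]
If the left side is nonzero, the bounds in (N3) hold for all tubes of $\mZ$. Since $\delta/2=20\eta$, they give
\[
 \Big|\iint h\,d\xi\Big|+\frac12\iint h^2\le\sum_{i\in J'}C\ell_i^{-\eta}\le2|J'| .
\]
The shift $h$ is bounded, has nonrandom compact support, and is adapted in reversed time. By Girsanov's theorem,
\[
 \EE\Big[G_\mZ(\xi+h)\exp\Big(-\iint h\,d\xi-\frac12\iint h^2\Big)\Big]=\EE G_\mZ(\xi).
\]
Thus $\EE\mu^{b(\mZ)}(E_\mZ)\le e^{4|J'|}\EE G_\mZ$, and \eqref{E:sumG} gives \eqref{E:isogoal}.
\end{proof}

We can now prove (P2). Let $b_i$ be uniform in $\mB_i$ if $i\in J$ and $\ell_i\ge\ell_0$, and let $b_i=0$ otherwise. By \eqref{E:shear}, the quantity in (P2) is the average over $b$ of
\[
 \EE\mu^b\Big(\prod_{i\notin J}e^{-|\Delta_i|^2/\ell_i};\ X-b\text{ lingers in }I_i\text{ for all }i\in J\Big).
\]
Split this according to the set $J'\subset J$ of indices of normal intervals. If $\sum_{J'}\log\ell_i\ge S/6$, Lemma \ref{L:isolate} bounds the average contribution by $\prod_{J'}C\ell_i^{-2\eta}\le C^ke^{-\eta S/3}$.

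Otherwise $\sum_{J\setminus J'}\log\ell_i\ge S/6$. Given $X_{t_i}=x_i$ for all $i$, the portions of the path are independent with laws $\mu^{x_{i-1},x_i}$, and these laws depend on independent parts of the disorder. By Lemmas \ref{L:density} and \ref{L:normal} and the Schwarz inequality, for the $x$ which contribute,
\[
 \EE\Big[\varrho(x)\prod_{i\in J\setminus J'}\mu^{x_{i-1},x_i}(\text{not normal})\Big]\le C^k\ell_0^{18k}e^{-3S}.
\]
We integrate this against $\prod_{i\notin J}e^{-|\Delta_i|^2/\ell_i}$, over the set where $|\Delta_i-b_i|\le\ell_i^{1/2+\eta}$ for $i\in J$. The integration gives a factor at most $C^ke^{2S}$. Summing over the at most $2^k$ sets $J'$ completes the proof of (P2).

\section{Proof of Proposition \ref{P:sparse}}\label{S:sparse}

From a typical point, $\log Z_{r,r+t}(x)$ is about $-a(t)$. Along a long polymer it must average nearly $0$, since otherwise the polymer would not attain the free energy $f$. If $a(t)$ is comparable to $\alpha(t)$, this gap gives a test which distinguishes points of the polymer from typical points. We will find such tests at enough separated scales, and combine them.

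For $s,t\ge3$ let
\[
 g_{s,t}=\sup_x\Big(\log\oZ_{s,s+t}(x)-\frac{|x|^2}s\Big).
\]
By \eqref{E:submean}, $g_{s,t}\le\log\int p_s(x)\oZ_{s,s+t}(x)dx+C\log s$. Up to a bounded factor, the ratio of $Z_{s+t}$ to this integral is an average of a product of factors $W$, one for $[0,s]$ and two for unit intervals. The averaging measure does not depend on the disorder in these three intervals. So Jensen's inequality and \eqref{E:tails} give
\begin{equation}\label{E:gZ}
 \log Z_{s+t}\ge g_{s,t}-Y,\qquad Y\ge0,\quad\EE(Y\mid g_{s,t})\le C\alpha(s).
\end{equation}
For $t\ge2s$ we have $p_s(x)p_t(y-x)p_s(y)\ge t^{-C}e^{-|v|^2/s}$. The same argument, applied at both ends of $Z_{0,t+2s}(0,0)$, gives
\begin{equation}\label{E:GammaA}
 \EE\Gamma_t^s\le-A(t+2s)+C\alpha(s)+C\log t .
\end{equation}
Also for $t\ge2s$, applying \eqref{E:submean} in the variable $y$ shows that, after a time shift,
\begin{equation}\label{E:gGamma}
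 g_{2s,t}\ge\Gamma_t^s-C\log t .
\end{equation}

Our first lemma says that a rare gain becomes a typical fluctuation if one waits long enough.

\begin{lemma}\label{L:wait}
{\rm(i)} There is $K_3$ such that $D(T)\ge c\log T$ for $T\ge T_0:=e^{K_3/\beta^2}$.

{\rm(ii)} If $\PP(g_{s,t}\ge\lambda)\ge p$, then
\[
 \lambda\le C\big(D(5(s+t)/p)+\alpha(s)+\log(4/p)\big).
\]
\end{lemma}

\begin{proof}
Write $h_t=\log Z_t$, and let $T=Nn$ with $Np\le5$. Suppose that trials are started at some of the times $jn$, $j<N$, with the following properties. Given the past, each succeeds with probability at most $p$. A successful trial ends at a stopping time at which $h$ has increased by at least $\lambda'\ge0$ since the trial began. The event $E$ that some trial ends successfully by time $T$ has probability at least $1/4$.

Let $\tau'$ and $\tau$ be the start and end of the first successful trial. Then $\EE[|h_{\tau'}|;E]\le NpD(T)$. Also, by Jensen's inequality, the conditional mean of $h_T$ given the past at time $\tau$ is at least $h_\tau-D(T)$. Hence $D(T)\ge\EE[h_T;E]\ge\lambda'/4-6D(T)$, that is,
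\begin{equation}\label{E:trial}
 \lambda'\le28D(T).
\end{equation}

For (ii), take $n=s+t$ and $N=\lceil4/p\rceil$. By \eqref{E:gZ}, each $x$ satisfies $\log Z_{jn,(j+1)n}(x)\ge\lambda-C\alpha(s)$ with probability at least $p/2$. So, with conditional probability at least $p/4$, these points have mass at least $p/4$ for the endpoint distribution of $\mu_{jn}$. In that case $h$ increases over the block by at least $\lambda'=\lambda-C\alpha(s)-\log(4/p)$. Using independent randomness to make the success probability exactly $p/4$, we obtain (ii) from \eqref{E:trial}.

For (i), recall that $e^{-\gamma t}Z_t$ is a positive continuous martingale. So $h_t=M_t-Q_t/2+\gamma t$ for a martingale $M$ with quadratic variation $Q$. Let $\lambda$ be large, $n=\lambda/\gamma$, $p=P(\mN\ge2\sqrt\lambda)$ and $N=\lceil4/p\rceil$. A trial lasts until $Q$ has increased by $\lambda$, and succeeds if $M$ has then increased by at least $2\lambda$. The next trial starts at the next multiple of $n$. By time change, each trial succeeds with conditional probability at most $p$, and ends in failure with conditional probability at most $1-p$.

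Suppose $D(T)\le\lambda/100$. The increments over one block satisfy $\Delta h=\Delta M-\Delta Q/2+\lambda$. Hence $\EE(\Delta M)^2=\EE\Delta Q\le3\lambda$, and then $\PP(\Delta Q<\lambda)\le1/4$. Every block with $\Delta Q\ge\lambda$ contains the end of a trial. So with probability at least $1/2$, at least $N/2$ trials end by time $T$, and $\PP(E)\ge1/2-e^{-2}$. Thus \eqref{E:trial} holds with $\lambda'=\lambda$, a contradiction. Therefore $D(T)>\lambda/100$, where $T\le e^{C\lambda}/\gamma$. Now (i) follows from Lemma \ref{L:gamma} and monotonicity of $D$.
\end{proof}

Next we show that growth of $\alpha$ is soon reflected in $D$.

\begin{lemma}\label{L:growth}
There are constants $\epsilon_0>0$ and $C_0\ge1$ as follows. If $s=2^{k-j}\ge4$, $n=2^k$ and $\alpha(s)\le\epsilon_0\alpha(n)$, then
\[
 \max\big(\log n,D(2^{k+C_0j})\big)\ge c\,\alpha(n).
\]
\end{lemma}

\begin{proof}
Write $\alpha=\alpha(n)$. We may assume $\log n\le\epsilon_0\alpha$ and $D(n)\le\alpha/10$. The constants $C$ below do not depend on $\epsilon_0$, which is chosen small at the end. We claim that there are $t\in[2s,n]$ and $\lambda\ge-\alpha/2$ with
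\begin{equation}\label{E:claim}
 \PP(\Gamma_t\ge\lambda)\ge e^{-Cj},\qquad\lambda\ge\EE\Gamma_t^s+\alpha/10 .
\end{equation}
There is $r\le n$ with $A(r)\ge0.9\alpha$ or $\kappa(r)\ge0.9\alpha$, and $r>4s$ by \eqref{E:doubling}.

If $A(r)\ge0.9\alpha$, let $t=r-2s$. Then $\EE\Gamma_t^s\le-0.8\alpha$ by \eqref{E:GammaA}, while $\EE\Gamma_t\ge-0.2\alpha$ by \eqref{E:ZGamma}. As $\EE(\Gamma_t)_+^2\le C\alpha^2$, we get $\PP(\Gamma_t\ge-\alpha/2)\ge c$, which proves the claim.

If $\kappa(r)\ge0.9\alpha$, put $\kappa'(t)=\max(\kappa(t),\log t)$. Let $t$ be the first of $r,r/2,\dots$ with $\kappa'(t/2)<2^{-1/j}\kappa'(t)$. Since $\alpha(2s)<0.45\alpha$, this occurs within $j$ steps and with $t>2s$. So $\kappa(t)=\kappa'(t)\ge0.45\alpha$. The variable $U=\exp((\Gamma_t)_+/\kappa(t))$ has mean $2$, and $\EE U^{2^{1/j}}\le C$ by Lemma \ref{L:Gamma}(ii). By H\"older's inequality, $\PP(U>3/2)\ge e^{-Cj}$. With \eqref{E:GammaA} this proves the claim, for $\lambda=0.18\alpha$.

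By Lemma \ref{L:Gamma}(i) with $\epsilon=1/8$, the region $|v|^2\ge C'jt\alpha$ produces a value at least $\lambda$ in the supremum defining $\Gamma_t$ with probability at most $Ce^{-C'j/8}$. For large $C'$ this is less than half the bound in \eqref{E:claim}. The complementary ball is covered by $e^{Cj}$ balls of radius $(s\alpha/20)^{1/2}$. On each of these, $w_t$ is at most $\alpha/20$ plus a copy of $\Gamma_t^s$. Hence $\PP(\Gamma_t^s\ge\lambda-\alpha/20)\ge e^{-Cj}$.

Let $q$ be the function in \eqref{E:ehr} for $\Gamma_t^s$. We have shown that for some $z\le C\sqrt j$,
\[
 q(z)\ge\lambda-\alpha/20\ge q(0)+\alpha/20 .
\]
By convexity $q(40z)\ge\alpha$, so $\PP(\Gamma_t^s\ge\alpha)\ge e^{-Cj}$. Now \eqref{E:gGamma} and Lemma \ref{L:wait}(ii) give, since $j\le2\log n$,
\[
 \alpha\le CD(2^{k+C_0j})+C\alpha(s)+C\log n .
\]
For small $\epsilon_0$ the last two terms total at most $\alpha/2$.
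\end{proof}

The third lemma converts fluctuations into a deficit in the mean. It uses the finite range of the disorder.

\begin{lemma}\label{L:deficit}
For every $c_1>0$ there is $c_2>0$ such that if $\alpha\ge\alpha(t)$ is sufficiently large and $\EE|\log Z_t|\ge c_1\alpha$, then $a(t)\ge c_2\alpha$.
\end{lemma}

\begin{proof}
Constants here may depend on $c_1$. We may assume $a(t)\le c_1\alpha/2$. By \eqref{E:tails}, both $\{\log Z_t\ge c_1\alpha/8\}$ and $\{\log Z_t\le0\}$ then have probability at least $c$.

Fix $v\in\RR^2$ with $Nt|v|^2=K\alpha$, where first $K$ and then $N$ will be chosen large. Define chains $Y^\pm$ from $0$ by sampling $Y_{j+1}^\pm$ from the density
\[
 Z_{jt,(j+1)t}(Y_j^\pm,y)\exp\big(\pm v\cdot(y-Y_j^\pm)-t|v|^2/2-h_j^\pm\big),
\]
where $h_j^\pm$ normalizes. By shear invariance, given the past of the disorder and of both chains, the pair $(h_j^\pm,\,Y_{j+1}^\pm-Y_j^\pm\mp tv)$ has the law of $(\log Z_t,X_t)$ under $\bP_t$. Here $X_t$ is centered, and $\bE_t\max|X|^4\le C(t\alpha)^2$ by Lemma \ref{L:displ} and \eqref{E:tails}. So for large $K$ and all $N/2\le j<N$,
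\[
 |Y_j^+-Y_j^-|\ge\tfrac12\sqrt{KNt\alpha}\quad\text{with probability at least }1/2 .
\]
Restricting $Z_t$ to paths with $\max|X|\le K'\sqrt{t\alpha}$ lowers it by more than a factor $2$ with probability at most $C/K'^4$. For large $N$, on the displayed event the restricted versions of $h_j^+$ and $h_j^-$ are conditionally independent. Choosing $K'$ large before $N$, we conclude that the martingale differences $d_j=h_j^+-h_j^-$ have second moment at least $c\alpha^2$ for $j\ge N/2$. Their fourth moments are at most $C\alpha^4$. By the Burkholder and H\"older inequalities, $\|\sum_{j<N}d_j\|_1\ge c\sqrt N\alpha$.

Let $S^\pm=\sum_{j<N}h_j^\pm\mp v\cdot Y_N^\pm+Nt|v|^2/2$. Given the disorder, $e^{S^\pm}$ has mean $Z_{Nt}$. So $\max(S^+,S^-)$ has mean at most $\log2-a(Nt)\le\log2$. Since $\|v\cdot Y_N^\pm\|_1\le C\alpha$, this yields
\[
 -Na(t)+c\sqrt N\alpha-C\alpha\le\log2,
\]
with $c,C$ independent of $N$. Taking $N$ large proves the lemma.
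\end{proof}

The last lemma describes what the polymer sees along its path.

\begin{lemma}\label{L:path}
Given $\epsilon>0$, the following holds for all sufficiently large $K_4$ and $T$. Let $3\le n\le T^{1/25}$, $\alpha\ge\alpha(n)$ and $r_0\in[0,n)$. Put $r_j=r_0+jn$, $x_j=X_{r_j}$ and $N=\lfloor(T-r_0)/n\rfloor$. Then with $\bP_T$-probability at least $1-\exp(-T^{0.91})$,
\[
 \sum_{j<N}\frac{|x_{j+1}-x_j|^2}n\le C\alpha N,\qquad\sum_{j<N}\min\Big(\frac{\log\oZ_{r_j,r_{j+1}}(x_j)}\alpha,K_4\Big)\ge-\epsilon N .
\]
Here $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
Let $\oZ[\cdot]$ denote the partition function for $(x_0,\dots,x_N)$ in which $x_0$ has its Brownian law and the steps have kernels $\oZ_{r_j,r_{j+1}}$. Let $E$ be an event determined by the $x_j$ and these kernels. Given the disorder on which the kernels depend, $Z_T[E]$ has mean at most $e^{Cn}\oZ[E]$. Also $N\ge T^{0.96}-2$, so for each fixed $c'>0$, \eqref{E:conc} and Lemma \ref{L:Gamma}(iii) give $\PP(Z_T\le e^{-c'N})\le\exp(-cT^{0.92})$. So we may discard $E$ if $\oZ[E]\le e^{-cN}$ off an event of probability $Ce^{-cN}$.

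Put $x_{-1}=0$ and $\mK=\sum_{j=0}^N|x_j-x_{j-1}|^2/n$. Let $z_j\in\ZZ^2$ index the square of side $\sqrt{n\alpha}$ containing $x_j$. Since $E^Xe^{\mK/4}\le2^{N+1}$, the Brownian expectation of $e^{\mK/8}$ on a given sequence of squares is at most
\[
 2^{N+1}\exp\Big(-\frac\alpha8\sum_j\Big(\frac{|z_j-z_{j-1}|^2}2-2\Big)\Big).
\]
On a pair of squares, $\log\oW$ is at most $\alpha$ plus a copy of $\Gamma_n$. Summing over sequences, we get $\EE\,\oZ[e^{\mK/8}]^{1/\alpha}\le C^N$. So for large $C$ we may discard $\{\mK>C\alpha N\}$. On the remaining paths $\sum|z_j-z_{j-1}|^2\le CN$.

Write $h_j=\log\oZ_{r_j,r_{j+1}}(x_j)$. Then $\oZ[\exp(-\sum h_j)]=1$ identically, so we may discard $\{\sum h_j\le-\epsilon\alpha N/2\}$.

It remains to control the truncation. Let $G_j(z)$ be the supremum of $\alpha^{-1}\log\oZ_{r_j,r_{j+1}}(x)$ over $x$ in the square $z$. By Lemma \ref{L:Gamma}(i), $\EE e^{G_j(z)}\le C$. To indices $-1=j_0<j_1<\dots<j_p<N$ and squares $y_0=0,y_1,\dots,y_p$ assign the weight
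\[
 \prod_{i=1}^p\exp\Big(G_{j_i}(y_i)-K_4-\epsilon'(j_i-j_{i-1})-\epsilon'\frac{|y_i-y_{i-1}|^2}{j_i-j_{i-1}}\Big).
\]
The expected sum of all weights is at most $\sum_p(Ce^{-K_4}/\epsilon'^3)^p$, which is at most $2$ for large $K_4$. So off an event of probability $2e^{-\epsilon'N}$, every weight is at most $e^{\epsilon'N}$. Apply this to the indices with $h_j>K_4\alpha$, and to the squares $z_j$. By the Schwarz inequality we get $\sum_j(h_j/\alpha-K_4)_+\le C\epsilon'N$. Choose $\epsilon'=\epsilon/2C$.
\end{proof}

We now select the scales. Using \eqref{E:doubling}, fix $\rho>\max(1/\epsilon_0,\alpha(4))$, independent of $\beta$, with $\alpha(2t)\le\rho\,\alpha(t)$. For $i\ge1$ let $k_i$ be the least $k$ with $\alpha(2^k)\ge\rho^i$. Then
\[
 \rho^i\le\alpha(2^{k_i})<\rho^{i+1},\qquad3\le k_i\le2\rho^{i+1},
\]
and $k_i$ is strictly increasing. Let $k_*=\lfloor\log_2T^{1/25}\rfloor$. For $k_i<k_*$ put $m_i=\min(k_{i+1},k_*)-k_i$.

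Call $i$ \emph{good} if $m_{i'}\le(1+1/4C_0)^{i-i'}m_i$ for all $i'<i$. For every $i$ there is a good $i'\le i$ with $m_i\le(1+1/4C_0)^{-(i-i')}m_{i'}$. So the good indices carry a fixed fraction of $\sum m_i$.

Let $J$ be a large constant and let $i>J$ be good. We claim that some $l\in(i-J,i]$ satisfies
\begin{equation}\label{E:select}
 k_l+2C_0m_{l-1}\le k_i+m_i/2 .
\end{equation}
If not, $k_i+m_i/2-k_l$ grows by a factor at least $1+1/2C_0$ each time $l$ decreases by one. Then $m_{i-J}\ge(1+1/2C_0)^{J-1}m_i/4C_0$, which contradicts goodness for large $J$.

Discard the good $i$ below a large constant, and those with $2^{k_i+m_i/2}<T_0$. This removes at most $C+2\log_2T_0$ from $\sum m_i$. Since $T\ge\ell_0^{1/3}$ and $K_2$ is large, the remaining $m_i$ still sum to at least $c\log T$.

For a remaining $i$, put $\alpha_i=\rho^{i+2}\ge\alpha(2^{k_i+m_i})$. Apply Lemma \ref{L:growth} with $k=k_l$ and $j=m_{l-1}+1$. With \eqref{E:select} and Lemma \ref{L:wait}(i), it gives $D(2^{k_i+m_i/2})\ge c\alpha_i$. By Lemma \ref{L:deficit} there are a constant $\epsilon>0$ and times
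\[
 t_i\le2^{k_i+m_i/2}\quad\text{with}\quad a(t_i)\ge5\epsilon\alpha_i .
\]
Let $s_i=2^{k_{i-J'}}$, where $J'$ is a large constant depending on $\epsilon$. Then $\alpha(s_i)\le\rho^{-J'}\alpha_i$. This forces $t_i\ge2s_i$, because $a\le2\alpha(s_i)$ on $[0,2s_i]$. Finally, keep only one residue class of $i$ modulo $J'+1$, chosen so that still $\sum m_i\ge c\log T$. The intervals $(s_i,t_i)$ are now disjoint.

Let $g_i=g_{s_i,t_i-s_i}$, and let $\psi_i$ be $g_i/\alpha_i$ truncated to $[-K_4,K_4]$. These variables are independent. By \eqref{E:gZ}, $\EE g_i\le-4\epsilon\alpha_i$. Since $g_i\ge\log\oZ_{s_i,t_i}(0)$, \eqref{E:tails} gives $\EE\psi_i\le-3\epsilon$ for large $K_4$. We claim that for a constant $c_3\le1$,
\begin{equation}\label{E:test}
 \EE\exp\big(c_3m_i(\psi_i+2\epsilon)\big)\le1 .
\end{equation}
For bounded $m_i$ this follows from Hoeffding's lemma. For large $m_i$, apply Lemma \ref{L:wait}(ii) with $p=5\cdot2^{-m_i/2}$. As $D(2^{k_i+m_i})\le C\alpha_i$ and $m_i\le2\alpha_i$, it shows that $\PP(g_i\ge C\alpha_i)<p$. So the function $q$ in \eqref{E:ehr} for $g_i$ satisfies
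\[
 q(0)\le-4\epsilon\alpha_i,\qquad q(c\sqrt{m_i})\le C\alpha_i .
\]
By convexity, $q(c'\sqrt{m_i})\le-3\epsilon\alpha_i$ for a smaller constant $c'$. Thus $\PP(\psi_i>-3\epsilon)\le e^{-cm_i}$, and \eqref{E:test} follows because $\psi_i\le K_4$.

Let $\psi_i(r,x)$ be the space-time translate of $\psi_i$, and set $T'=T-T^{1/25}$. Taking the point $X_{r+s_i}$ in the supremum which defines $g_i$, we have for $|y|\le1$
\[
 g_i(r,X_r+y)\ge\log\oZ_{r+s_i,r+t_i}(X_{r+s_i})-\frac{2|X_{r+s_i}-X_r|^2+2}{s_i}.
\]
Apply Lemma \ref{L:path}, with $\epsilon/2$ in place of $\epsilon$. Use its second estimate with $(n,\alpha)=(t_i-s_i,\alpha_i)$, and its first with $(n,\alpha)=(s_i,\alpha(s_i))$. By Markov's inequality, with probability at least $1-\exp(-T^{0.9})$ these estimates hold, for every $i$, for all but a fraction $1/T$ of the offsets $r_0$. Now integrate over $r_0$. Because of the truncation, the exceptional offsets and the ends of $[0,T]$ contribute $O(T^{1/25})$. Since $\alpha(s_i)/\alpha_i$ is small, we obtain
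\begin{equation}\label{E:along}
 \int_0^{T'}\psi_i(r,X_r+y)\,dr\ge-\epsilon T'\quad\text{for all }i\text{ and }|y|\le1 .
\end{equation}

Define $\Lambda=c_3\sum_im_i$, so that $c\log T\le\Lambda\le\log T$, and
\[
 V=\sum_ic_3m_i(\psi_i+2\epsilon),\qquad\chi(r,x)=\min\Big(1,\Big(V(r,x)-\frac{\epsilon\Lambda}4\Big)_+\Big)\one_{\{r\le T'\}} .
\]
Property (a) is clear. By \eqref{E:test} and independence, $\EE e^V\le1$. So $\EE\chi\le e^{-\epsilon\Lambda/4}$, which is (b). A shift of $\xi$ bounded by $\vartheta$ changes each $g_i$ by at most $\beta\vartheta T^{1/25}$, which gives (c). On the event \eqref{E:along}, the average of $V(r,X_r+y)$ over $[0,T']$ is at least $\epsilon\Lambda$, while $V\le(K_4+2\epsilon)\Lambda$ everywhere. Hence $V\ge\epsilon\Lambda/2$, and so $\chi=1$, for a fixed fraction of the time. This proves (d), and completes the proofs of Proposition \ref{P:sparse} and Theorem \ref{T:main}.

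\section{Proof of Theorems \ref{T:order} and \ref{T:highd}}\label{S:more}

\begin{proof}[Proof of Theorem \ref{T:order}]
The lower bound is part of Theorem \ref{T:main}. For the upper bound, let $Z=E^Xe^{H_{0,T}+uL_T}$. We use a fact due to Chen \cite{Ch23}: if $Y$ is a convex Lipschitz function of a Gaussian vector, then $\theta\mapsto\theta^{-1}\log\EE e^{\theta Y}$ is convex on $[0,\infty)$. Indeed, the Bou\'e--Dupuis formula \cite{BD98} writes it as the supremum over adapted $h$ of $\EE[Y(\xi+\theta h)-\theta\|h\|^2/2]$. Taking $Y=\log Z$ and $\theta=0,1,2$ gives
\[
 \EE\log Z\ge2\log\EE Z-\tfrac12\log\EE Z^2 .
\]
On $\RR^4$ let $V_1=u\one_B(x)+u\one_B(y)$ and $V_2=\beta^2R(x-y)$. Let $F_2$ be the top of the spectrum of $\frac12\nabla^2+V_1+V_2$. By the Feynman--Kac formula,
\[
 f^q(\beta,u)\ge f^a(\beta,0)+2F(u)-F_2/2 .
\]
So the polymer is pinned if $F_2\le3F(u)$. We verify this for $u=(1+\epsilon)\beta^2/2\pi$, with $0<\epsilon<1$ fixed and $\beta$ small.

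Let $G=(3F(u)-\frac12\nabla^2)^{-1}$ and $n_{ij}=\|V_i^{1/2}GV_j^{1/2}\|$. We need $\|G^{1/2}(V_1+V_2)G^{1/2}\|\le1$. This norm equals that of the block operator $(V_i^{1/2}GV_j^{1/2})_{i,j\le2}$. So it suffices that $n_{11},n_{22}<1$ and
\begin{equation}\label{E:block}
 n_{12}^2\le(1-n_{11})(1-n_{22}).
\end{equation}

On a bounded subset of $\RR^2$, the kernel of $(\lambda-\frac12\nabla^2)^{-1}$ equals $\frac1{2\pi}\log(1/\lambda)$ plus a kernel which converges in Hilbert--Schmidt norm as $\lambda\to0$. Since $u\|\one_B(F(u)-\frac12\nabla^2)^{-1}\one_B\|=1$, it follows that $e^{2/u}F(u)$ has a finite positive limit as $u\to0$. Hence $2F((1+u/10)u)\le3F(u)$ for small $u$, which says that $n_{11}\le(1+u/10)^{-1}$.

Next, $G\le(3F(u)-\nabla_{x-y}^2)^{-1}$, where the Laplacian acts on the relative coordinate. The same expansion gives
\[
 n_{22}\le\beta^2\Big(\frac1{4\pi}\log\frac1{F(u)}+C\Big)\le\frac1{1+\epsilon}+C\beta^2\le1-\frac\epsilon3 .
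\]

We bound $n_{12}$ as in \cite{DFT94}. The kernel of $G$ between $(x,y)$ and $(z,z+w)$ is at most $C/(|z-x|^2+|y-x-w|^2)$. For fixed $x,w$ this defines a bounded operator from $L^2(dz)$ to $L^2(dy)$, by the Schur test with the function $|\cdot|^{-1}$ after translation. Only $|x|\le1$ and $|w|\le2$ occur, so $n_{12}^2\le Cu\beta^2$. The right side of \eqref{E:block} is at least $cu\epsilon$, so \eqref{E:block} holds for small $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:highd}]
The proofs of (P1) and \eqref{E:expand} are valid for all $d\ge2$, with constants depending only on $d$. For $d\ge3$, the bound $\Theta\le1$ shows that the integral in \eqref{E:expand} is at most $2^k$.
\end{proof}

\section{The Excluded Case $d=1$, and Other Remarks}\label{S:remarks}

For $d=1$ the polymer is expected to wander a distance $T^{2/3}$, and so to spend time $T^{1/3}$ near the line. This is also the size of its free energy fluctuations. The defect is then marginal for the disordered polymer, and a small gain in exponents such as (P2) cannot decide the question. In $d=2$ the defect is marginal for Brownian motion, which is why any polynomial gain suffices.

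We have used shear invariance and Gaussian convexity throughout, and the proofs do not cover lattice polymers with general disorder. We have also shown that the contact time is bounded only for $u<K_1\beta^2$, not for all $u<u_c^q(\beta)$, and we have no result on the order of the transition.

Finally, $\beta^2/2\pi$ is the value of $u$ at which $1/F(u)$, the correlation length without disorder, matches on a logarithmic scale the length at which the second moment of $\tZ$ becomes large. We conjecture that $u_c^q(\beta)\sim\beta^2/2\pi$ as $\beta\to0$.

\begin{thebibliography}{99}

\bibitem{Al08} K. S. Alexander, The effect of disorder on polymer depinning transitions, \emph{Comm. Math. Phys.} \textbf{279} (2008).

\bibitem{AY15} K. S. Alexander and G. Y{\i}ld{\i}r{\i}m, Directed polymers in a random environment with a defect line, \emph{Electron. J. Probab.} \textbf{20} (2015).

\bibitem{AZ09} K. S. Alexander and N. Zygouras, Quenched and annealed critical points in polymer pinning models, \emph{Comm. Math. Phys.} \textbf{291} (2009).

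\bibitem{AZ10} K. S. Alexander and N. Zygouras, Equality of critical points for polymer depinning transitions with loop exponent one, \emph{Ann. Appl. Probab.} \textbf{20} (2010).

\bibitem{AZ13} K. S. Alexander and N. Zygouras, Subgaussian concentration and rates of convergence in directed polymers, \emph{Electron. J. Probab.} \textbf{18} (2013).

\bibitem{BK93} L. Balents and M. Kardar, Delocalization of flux lines from extended defects by bulk randomness, \emph{Europhys. Lett.} \textbf{23} (1993).

\bibitem{BSS14} R. Basu, V. Sidoravicius and A. Sly, Last passage percolation with a defect line and the solution of the slow bond problem, arXiv:1408.3464.

\bibitem{BSS23} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, preprint (2023).

\bibitem{BL17} Q. Berger and H. Lacoin, The high-temperature behavior for the directed polymer in dimension $1+2$, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{53} (2017).

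\bibitem{BL18} Q. Berger and H. Lacoin, Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift, \emph{J. Inst. Math. Jussieu} \textbf{17} (2018).

\bibitem{BN26} Q. Berger and S. Nakajima, Sharp behavior of the free energy for the two-dimensional directed polymer model, arXiv:2605.30707.

\bibitem{BD98} M. Bou\'e and P. Dupuis, A variational representation for certain functionals of Brownian motion, \emph{Ann. Probab.} \textbf{26} (1998).

\bibitem{BM87} J. Bourgain and V. D. Milman, New volume ratio properties for convex symmetric bodies in $\RR^n$, \emph{Invent. Math.} \textbf{88} (1987).

\bibitem{Ch23} W.-K. Chen, A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses, preprint (2023).

\bibitem{DFT94} G. F. Dell'Antonio, R. Figari and A. Teta, Hamiltonians for systems of $N$ particles interacting through point interactions, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} \textbf{60} (1994).

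\bibitem{DEP24} B. Dembin, D. Elboim and R. Peled, Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation, \emph{Geom. Funct. Anal.} \textbf{34} (2024).

\bibitem{DGLT09} B. Derrida, G. Giacomin, H. Lacoin and F. L. Toninelli, Fractional moment bounds and disorder relevance for pinning models, \emph{Comm. Math. Phys.} \textbf{287} (2009).

\bibitem{Eh83} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} \textbf{53} (1983).

\bibitem{HN95} T. Hwa and T. Nattermann, Disorder-induced depinning transition, \emph{Phys. Rev. B} \textbf{51} (1995).

\bibitem{Ju22} S. Junk, New characterization of the weak disorder phase of directed polymers in bounded random environments, \emph{Comm. Math. Phys.} \textbf{389} (2022).

\bibitem{KL95} H. Kinzelbach and M. L\"assig, Depinning in a random medium, \emph{J. Phys. A} \textbf{28} (1995).

\bibitem{La10} H. Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$, \emph{Comm. Math. Phys.} \textbf{294} (2010).

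\bibitem{La11} H. Lacoin, Influence of spatial correlation for directed polymers, \emph{Ann. Probab.} \textbf{39} (2011).

\bibitem{LX26} Z. Liu and Z. Xie, Moments comparison inequalities for critical 2d stochastic heat flow, polymers and GMC, arXiv:2609.12820.

\bibitem{MVV87} K. Mulmuley, U. V. Vazirani and V. V. Vazirani, Matching is as easy as matrix inversion, \emph{Combinatorica} \textbf{7} (1987).

\bibitem{NP95} C. M. Newman and M. S. T. Piza, Divergence of shape fluctuations in two dimensions, \emph{Ann. Probab.} \textbf{23} (1995).

\bibitem{PV18} G. Paouris and P. Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} \textbf{46} (2018).

\bibitem{TL93} L.-H. Tang and I. F. Lyuksyutov, Directed polymer localization in a disordered medium, \emph{Phys. Rev. Lett.} \textbf{71} (1993).

\end{thebibliography}

\end{document}
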